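# Non-complex symplectic 4-manifolds with $b^+=1$ and $c_1^2>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Park characterized rational and ruled surfaces among minimal symplectic 4-manifolds with $b^+=1$ by the vanishing of a Seiberg–Witten invariant, and obtained simply connected non-complex examples with $c_1^2=0$. For $c_1^2>0$ and $H_1=0$ we refine his dichotomy to a trichotomy, one case of which contains no complex surface. We realize both non-rational cases by simply connected manifolds for every $c_1^2=1,\dots,7$. Thus, for each $2\le n\le 8$, there are two non-diffeomorphic minimal symplectic manifolds homeomorphic to $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, and at least one of them admits no complex structure.

## 1. Introduction

Symplectic manifolds are closed, connected and four-dimensional. We write $K$ for the canonical class and $SW^\circ$ for the small-perturbation Seiberg–Witten invariant.

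### Previous results

Park [P1] proved that a minimal symplectic manifold with $b^+=1$, $K$ non-torsion and $K^2\ge0$ is rational or ruled if and only if $SW^\circ=0$. He then showed that most of the Fintushel–Stern knot surgeries [FS2] on $E(1)$ along fibered knots are minimal symplectic manifolds without a complex structure. All of these have $K^2=0$.

Minimal symplectic manifolds homeomorphic to $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, which have $K^2=9-n$, are now known for all $2\le n\le8$ [Ba, P2, SS, A, AP1, BK1, FPS, AP2]. The case $n=2$ was recently revisited in [Ki, BK3]. Complex examples are known for $5\le n\le 8$ [Ba, LP, PPS].

Park's method does not apply in this range. Stipsicz and Szabó [SS, §4] showed that the only basic classes of these manifolds are $\pm K$, and that any two with the same $n$ have the same $SW^\circ$ up to sign. Stern [St, Problem 11] noted that Seiberg–Witten invariants can never distinguish more than two irreducible symplectic structures here, and asked whether more than two exist.

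To my knowledge, no simply connected minimal symplectic manifold with $b^+=1$ and $K^2>0$ had been shown to be non-complex, and no two homeomorphic non-rational ones had been shown to be non-diffeomorphic. We prove both.

### New results

Suppose $H_1(X;\mathbb Z)=0$ and $b^+(X)=1$. Choose a component of the positive cone in $H^2(X;\mathbb R)$, called the forward cone. For symplectic $X$ we choose the one containing $[\omega]$.

This choice gives a homology orientation and two chamber invariants $SW^\pm_X(k)$, defined for characteristic classes $k$, with the conventions of [P1, §2]. When $b^-\le 8$, the invariant $SW^\circ_X(k)$ equals $SW^+_X(k)$ or $SW^-_X(k)$ according as $k$ pairs positively or negatively with the forward cone. Put
$$\|SW_X\|=\sup_k\ \max\{|SW_X^+(k)|,\ |SW_X^-(k)|\}.$$
This number depends only on the oriented diffeomorphism type of $X$.

**Theorem A.** *Let $X$ be minimal symplectic with $H_1(X;\mathbb Z)=0$, $b^+=1$ and $K^2>0$. Exactly one of the following holds, and which one depends only on the oriented diffeomorphism type of $X$.*

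- *Type $0$: $X$ is rational and $SW^\circ_X=0$.*
- *Type $+$: $SW_X^\circ=e^{-K}-e^{K}$ and $\|SW_X\|=1$.*
- *Type $-$: $SW_X^\circ=-(e^{-K}-e^{K})$ and $\|SW_X\|=2$.*

*If $X$ has type $-$, then no $X\#r\overline{\mathbb{CP}}{}^2$, $r\ge0$, has a complex structure inducing its orientation. Moreover, $K$ is then represented by a connected embedded symplectic surface of genus $K^2+1$.*

The main result is that both non-rational types occur.

**Theorem B.** *For every $2\le n\le8$ there are minimal symplectic manifolds $X_n^+$ and $X_n^-$, of types $+$ and $-$, both homeomorphic to $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$. Consequently:*

1. *$X_n^+$ and $X_n^-$ are not diffeomorphic.*
2. *Neither $X_n^-$ nor any of its blow-ups admits a complex structure, with either orientation.*
3. *The topological manifold $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ has at least $2n-1$ pairwise non-diffeomorphic smooth structures that admit symplectic forms.*

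*Both types also occur with $K^2=8$ and $H_1=0$.*

So the two possibilities left open by [SS] are both realized, by different smooth manifolds. We do not decide whether there are more than two minimal examples for a given $n$.

The key step is Theorem C in §4: when a Luttinger surgery kills the last generator of $H_1$, reversing its sign reverses the type. The constructions are variants of those of Akhmedov–Park [AP2] and Baldridge–Kirk [BK2]. We give the fundamental group computations in full, since we need them for both signs. Signs of Seiberg–Witten invariants were used earlier, following Donaldson, to distinguish homotopy classes of almost complex structures on a fixed manifold [CLO].

## 2. Results we quote

In (F1)–(F5), $H_1(X;\mathbb Z)=0$ and $b^+(X)=1$ unless stated otherwise. Put $d(k)=\frac14(k^2-2e(X)-3\sigma(X))$. This is an even integer, and the invariants vanish when $d(k)<0$.

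**(F1) Wall crossing, conjugation and blow-up** [LL1, FS1, MS]. If $d(k)\ge0$, then
$$SW^-(k)-SW^+(k)=(-1)^{d(k)/2},\qquad SW^+(-k)=-SW^-(k).$$
On $X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $E$, we have $|SW^\pm(k+mE)|=|SW_X^\pm(k)|$ whenever $m$ is odd and $d(k+mE)\ge0$. The blow-up formula also holds for $b^+>1$.

**(F2) Taubes' theorems** [T1, T2, MS]. If $X$ is symplectic, then $SW^-(-K)=\pm1$. If $SW^-(-K+2C)\ne0$, then $C\cdot[\omega]\ge0$, with equality only for $C=0$. Both statements also hold for the invariant $SW$ of a symplectic manifold with $b^+>1$ and torsion-free $H_1$.

**(F3) Existence of curves** [T3, LL2]. Suppose $X$ is minimal symplectic, $C\ne0$ and $SW^-(-K+2C)\neq0$. Then $C$ is dual to $\sum m_jC_j$, where the $C_j$ are disjoint connected embedded symplectic surfaces of non-negative square. Each $m_j$ is positive, and equals $1$ unless $C_j$ is a torus of square zero.

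**(F4) Minimal manifolds.** Let $X$ be minimal symplectic. If $K\cdot[\omega]<0$, then $X$ is $\mathbb{CP}^2$ or $S^2\times S^2$ (Liu, Ohta–Ono; see [MS]). In all cases, every class in the forward cone is represented by a symplectic form with canonical class $K$ [LL3].

**(F5) Kähler surfaces** [FM]. If $X$ is Kähler and $SW^-(-K+2C)\ne0$, then the holomorphic line bundle with Chern class $C$ has a non-zero holomorphic section.

**(F6) Torus surgery** (Morgan–Mrowka–Szabó [MMS]; see the proof of Theorem 1 in [FPS]). Let $W$ be a compact oriented 4-manifold with $\partial W=T^3$ and $H_1(W)=\mathbb Z$. Let $\mu,\lambda$ be part of a basis of $H_1(\partial W)$, with $\mu=0$ in $H_1(W)$ and $\lambda$ a generator of $H_1(W)$. Let $W_j$ and $M$ be the fillings by $T^2\times D^2$ that kill $\lambda+j\mu$ and $\mu$, respectively. Suppose $b^+(W_j)=1$.

Restriction identifies each lattice $H^2(W_j)$ with the kernel of $H^2(W)\to H^2(\partial W)$. Choose forward cones that correspond under these identifications. Then, for suitable signs,
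$$SW^+_{W_j}(k)=\pm SW^+_{W_1}(k)\pm(j-1)\sum_{k'}SW_M(k'),$$
where $k'$ runs over the characteristic classes of $M$ with $k'|_W=k|_W$. The signs will not matter.

In [FPS] the formula is written for the chamber of an arbitrary period point. That version implies the one above. Indeed, blow up $W$ until $\hat k=k+E_1+\dots+E_r$ has negative square, choose a forward period point pairing positively with $\hat k$, and apply the blow-up formula to each term.

**(F7) Luttinger surgery** [ADK, HL]. Let $T$ be a Lagrangian torus with meridian $\mu$, and let $\lambda$ be the Lagrangian push-off of an essential simple closed curve on $T$. The *$\pm$-surgery on $T$ along $\lambda$* refills the complement of a neighbourhood $\nu T$ so as to kill $\mu\lambda^{\pm1}$. The result is symplectic, with the same form outside $\nu T$. The surgery preserves $e$, $\sigma$, minimality and symplectic Kodaira dimension.

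**(F8) Symplectic sums** [G, U]. After rescaling, two symplectic manifolds can be summed along square-zero symplectic surfaces of the same positive genus. Any isotopy class of orientation-preserving identification and any framings may be used. The forms are unchanged away from the surfaces. The sum is minimal if neither surface complement contains a symplectic $(-1)$-sphere and neither summand is an $S^2$-bundle with the surface as a section.

## 3. Proof of Theorem A

For symplectic $X$ with $H_1=0$ and $b^+=1$, define
$$\varepsilon(X,\omega)=SW^-_X(-K)\in\{1,-1\}.$$
Since $d(-K)=0$, wall crossing gives
$$SW_X^+(-K)=\varepsilon-1\in\{0,-2\}.\tag{1}$$
In particular, $\varepsilon$ can be read from $|SW^+_X(-K)|$, independently of sign conventions.

**Lemma 1.** *A compact complex surface $S$ with $H_1=0$ and $b^+=1$ has $\|SW_S\|\le1$.*

*Proof.* The surface is Kähler, since $b_1$ is even, and it has $p_g=q=0$. Suppose both $SW^+(k)$ and $SW^-(k)$ are non-zero, and write $k=-K+2C$. By conjugation, $SW^-$ is also non-zero on $-k=-K+2(K-C)$. By (F5), both $C$ and $K-C$ have non-zero holomorphic sections. Their product contradicts $p_g=0$.

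So one of $SW^\pm(k)$ vanishes for every $k$, and wall crossing bounds the other by $1$ in absolute value. ∎

Now let $X$ be as in Theorem A. Since $K^2>0$ and $b^+=1$, we have $K\cdot[\omega]\ne0$. If $K\cdot[\omega]<0$, then $X$ is $\mathbb{CP}^2$ or $S^2\times S^2$, and $SW^\circ=0$ because $X$ has a metric of positive scalar curvature.

Suppose $K\cdot[\omega]>0$. We first recall why the only basic classes are $\pm K$ (compare [SS, §4]). Let $SW^\circ(k)\ne0$, so that $k^2\ge K^2>0$. By conjugation we may assume that $-k$ lies in the forward cone, and then $SW^-(k)\neq0$.

By (F4), there is a symplectic form whose cohomology class and canonical class both equal $K$. Applying (F2) to it gives $(-k)\cdot K\le K^2$. The reverse Cauchy–Schwarz inequality in the forward cone gives
$$(-k)\cdot K\ge\sqrt{k^2K^2}\ge K^2.$$
Equality holds throughout, so $k=-K$. Therefore
$$SW^\circ_X=\varepsilon\,(e^{-K}-e^K).$$

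For $k\ne\pm K$, one chamber invariant vanishes, so both have absolute value at most $1$. By (1) and conjugation, $\|SW_X\|=1$ if $\varepsilon=1$, and $\|SW_X\|=2$ if $\varepsilon=-1$. This proves the trichotomy and its invariance.

Suppose $\varepsilon=-1$. Blowing up preserves $\|SW\|$ by (F1), so Lemma 1 excludes complex structures on all blow-ups.

Finally, $SW^-(K)=2$, so (F3) applies with $C=K$. Since $K^2>0$, some component $C_j$ has positive square. Its orthogonal complement is negative definite, so there is no other component. Thus $C_j$ represents $K$, and its genus is $K^2+1$ by adjunction. ∎

## 4. Opposite Luttinger surgeries have opposite signs

**Theorem C.** *Let $M$ be symplectic with $b_1(M)>0$. Let $(M_\pm,\omega_\pm)$ be the $\pm$-surgeries on a Lagrangian torus $T\subset M$ along $\lambda$. Suppose $H_1(M_\pm;\mathbb Z)=0$ and $b^+(M_\pm)=1$. Then*
$$\varepsilon(M_+,\omega_+)=-\varepsilon(M_-,\omega_-).$$

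*Proof.* Let $W=M\setminus\nu T$. The group $H_1(W)$ is cyclic, because its quotient by $\mu+\lambda$ vanishes. It surjects onto the infinite group $H_1(M)=H_1(W)/\langle\mu\rangle$. Hence $H_1(W)=H_1(M)=\mathbb Z$, the class $\mu$ is zero, and $\lambda$ is a generator. So (F6) applies, with $M_\pm=W_{\pm1}$.

Since $\mu$ bounds in $W$, some closed surface in $M$ meets $T$ once, so $[T]$ is primitive. Since $e+\sigma=2(1-b_1+b^+)$ is unchanged by the surgery, $b^+(M)=2$.

The symplectic forms of $M$, $M_+$ and $M_-$ agree on $W$. Thus the identification in (F6) takes $[\omega_+]$ to $[\omega_-]$ and $K_{M_+}$ to $K_{M_-}$. In particular it matches the forward cones. For $k=-K_{M_\pm}$, the sum in (F6) is
$$\sum_{i\in\mathbb Z}SW_M\big(-K_M+2i\,\mathrm{PD}[T]\big).$$
The torus $T$ is Lagrangian, so its symplectic area is zero. By (F2), only $i=0$ contributes, and the sum is $\pm1$. Taking $j=-1$ in (F6) gives
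$$SW^+_{M_-}(-K_{M_-})=\pm SW^+_{M_+}(-K_{M_+})\pm2.$$
Both invariants lie in $\{0,-2\}$ by (1). Reducing modulo $4$ shows that exactly one of them is zero. ∎

As a check, consider knot surgery on $E(1)$ along the trefoil and the figure-eight knot. Their monodromies differ by reversing one Dehn twist. The Fintushel–Stern formula [FS2] gives $|SW^+(-K)|=0$ and $2$, respectively.

## 5. Building blocks

Write $[g,h]=ghg^{-1}h^{-1}$. Let $Q=\mathbb R^2/\mathbb Z^2$ with origin $o$. Put $\eta=1/100$ and $c=(2\eta,2\eta)$. Let $D$ be the open disc of radius $\eta$ about $c$, let $P=Q\setminus D$, and let $L$ be the short segment from $o$ to $c$.

Give $Q\times Q$ the form $dx_1\wedge dx_2+dx_3\wedge dx_4$. Let $x,y,a,b$ be its four coordinate loops through the origin, in that order. The tori
$$T_1=\{x_2=\tfrac12,\ x_4=\tfrac23\},\qquad T_2=\{x_1=\tfrac12,\ x_4=\tfrac13\}$$
are disjoint and Lagrangian, and they lie in $P\times P$.

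**Lemma 2** (Baldridge–Kirk [BK1, BK2]). *In $\pi_1(P\times P\setminus(T_1\cup T_2))$ we have $[x,a]=[y,a]=1$. With suitable base paths and orientations:*

- *$T_1$ has meridian $[b^{-1},y^{-1}]$, and its two circle factors have Lagrangian push-offs $x$ and $a$;*
- *$T_2$ has meridian $[x^{-1},b]$, and its $x_2$-circle has Lagrangian push-off $y$.*

*The group $\pi_1(Q\times Q\setminus(T_1\cup T_2))$ is generated by $x,y,a,b$, and in it also $[x,y]=[a,b]=1$.*

*Proof.* Each commutation relation comes from a coordinate torus that misses $T_1\cup T_2$.

The $(x_2,x_4)$-coordinate torus meets $T_1$ once and misses $T_2$. In it use the base path $t\mapsto(0,-t/2,0,-t/3)$, $0\le t<1$. The meridian is then the boundary of the square spanned by $b^{-1}$ and $y^{-1}$. Translating the path around the $x_1$- and $x_3$-circles gives annuli in the complement, which identify the push-offs with $x$ and $a$. For $T_2$, argue in the same way with the $(x_1,x_4)$-torus and the path $(-t/2,0,0,t/3)$.

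For generation, cut along $x_4=0$ and $x_4=1/2$. Each half of the complement is $T^2$ times a punctured annulus, so its group is generated by $x,y,a$ and a meridian. Regluing adds the generator $b$. ∎

We now define pairs $(B_j,F_j)$ for $0\le j\le4$. In each, $F_j$ is a symplectic surface of genus two and square zero, $e(B_j)=j$, and $\sigma(B_j)=-j$.

**The block $B_0$.** Take $B_0=Q\times F$ with a product form, where $F$ has genus two, and $F_0=\{c\}\times F$.

**The blocks $B_1$ and $B_2$.** Let $V=\{c\}\times Q$ and $U_2=Q\times\{c\}$. Following [AP2], define a braided torus
$$U_1=\{((2s,t),\ c+\beta(s)):s,t\in\mathbb R/\mathbb Z\}\subset Q\times D,\qquad \beta(s)=\tfrac\eta4\big(e^{2\pi i\theta(s)}-1\big).$$
Here $\theta:\mathbb R\to\mathbb R$ is smooth, $\theta(s+\frac12)=\theta(s)+\frac12$, and $\theta=0$ on $[-\frac1{10},\frac1{10}]$. This torus is embedded, and the symplectic form restricts to $2\,ds\wedge dt$ on it. Over $|x_1|\le\frac15$ it consists of two flat sheets, whose second coordinates are $c$ and $c'=c-(\eta/2,0)$. Note that $c'\notin L$.

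For $i=1,2$, smooth the node $(c,c)$ of $V\cup U_i$ as follows. Take unitary coordinates $z,w$ on the two factors, centred at $c$, in which $L$ lies on the positive real axis. Replace $zw=0$ by
$$zw=\delta\,\chi(|z|^2+|w|^2).$$
Here $\chi\geq 0$ is a non-increasing cutoff function with very small support, equal to $1$ near $0$, and $\delta>0$ is small.

For $i=1$, blow up the remaining node $(c,c')$. For $i=2$, blow up two general points of the smoothed surface. This gives $F_i\subset B_i=T^4\#i\overline{\mathbb{CP}}{}^2$. All these changes occur outside $P\times P$, and $F_i$ misses $P\times P$.

**The blocks $B_3$ and $B_4$.** Start with $Q\times S^2$.

For $B_4$, take two parallel tori and one sphere fibre. Smooth both nodes and blow up four points of the resulting surface.

For $B_3$, take a torus $Q\times\{p\}$, a disjoint copy of the braided torus $U_1$, and two sphere fibres over the flat region. Smooth the two nodes on $Q\times\{p\}$ and one node on $U_1$. Blow up the other three nodes. The resulting surface is connected, has genus two, and has square $12-3\cdot4=0$.

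In both cases $\pi_1(B_j)=\mathbb Z^2$, with basis $g,h$ coming from $Q$. The two tori give a symplectic basis $e_1,f_1,e_2,f_2$ of $H_1(F_j)$, whose images are
$$(g,h,2g,h)\ \text{ in }B_3,\qquad (g,h,g,h)\ \text{ in }B_4.\tag{2}$$

**Lemma 3.** *Any manifold obtained by Luttinger surgeries from a symplectic sum of $(B_i,F_i)$ and $(B_j,F_j)$ is minimal. It has $e=4+i+j$ and $\sigma=-i-j$.*

*Proof.* The block $B_0$ is aspherical. In $B_1$ and $B_2$, a spherical class of square $-1$ is $\pm E$ for an exceptional class $E$ of the blow-up. Its intersection with the surface is $\pm2$ and $\pm1$, respectively.

In $B_3$ and $B_4$ such a class is $mS\pm E$, where $S$ is the sphere fibre. Its intersection with the surface is $3m\pm2$ and $2m\pm1$, respectively.

None of these numbers is zero, and no block is an $S^2$-bundle over a genus two surface. Minimality follows from (F8) and (F7). The formulas for $e$ and $\sigma$ follow from additivity. ∎

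For $i=1,2$ we need some loops on $F_i$:

- $\bar a,\bar b$ are the coordinate loops of $V$, based at $(c,o)$;
- $\bar x,\bar y$ are the coordinate loops of $U_i$, based at $(o,c)$. For $U_1$ these are $\{t=0\}$ and $\{s=0\}$.

The set $\tau=F_i\cap(L\times L)$ is an arc joining the two base points through the smoothed node. We use it to base all four loops at one point.

**Lemma 4.** *For $i=1,2$ there are a framing of $F_i$ and a base path such that the push-offs of $\bar a,\bar b,\bar y$ equal $a,b,y$ in $\pi_1(B_i\setminus(F_i\cup T_1\cup T_2))$. In $\pi_1(B_i\setminus(T_1\cup T_2))$, the loop $\bar x$ equals $x^2$ if $i=1$, and $x$ if $i=2$.*

*Proof.* Let $R$ be the disc obtained from the square $L\times L$ by deleting the corner where $zw<\delta\chi$. Consider the 2-complex
$$C=R\cup(y\times L)\cup(L\times a)\cup(L\times b).$$
It misses $T_1\cup T_2$ and the blow-up points. The coordinate circles of $Q$ miss $D$, and $c'\notin L$. Hence $C$ meets $F_i$ exactly in the graph $\Gamma=\bar a\cup\bar b\cup\tau\cup\bar y$.

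The direction pointing into $C$ is a nowhere-zero normal field to $F_i$ along $\Gamma$. It extends to a framing of $F_i$, because the normal bundle is trivial and $H^1(F_i;\mathbb Z)\to H^1(\Gamma;\mathbb Z)$ is onto. The push-off of $\Gamma$ lies in $C\setminus\Gamma$, which deformation retracts onto $a\cup b\cup y$. Choosing the base path in $R$ proves the first assertion.

The second assertion holds already in $Q\times(D\cup L)$, which misses $T_1\cup T_2$. Blowing up does not affect it. ∎

**Lemma 5** (compare [BK2]). *Let $X$ be a sum of $A$ and $Z$ along $F$. Suppose that an embedded sphere in $A$ meets $F$ transversely once, and that $\pi_1(F)\to\pi_1(Z)$ is onto. Then $\pi_1(X)$ is a quotient of $\pi_1(A)$. The induced map $H_1(A)\to H_1(X)$ kills the image of $\ker(H_1(F)\to H_1(Z))$.*

*Proof.* The sphere kills the meridian of $F$. So $\pi_1(A\setminus F)=\pi_1(A)$, and $\pi_1(Z\setminus F)\to\pi_1(X)$ factors through $\pi_1(Z)$. The latter group is generated by loops on a parallel copy of $F$, which also lies in $A\setminus F$. Both claims follow from van Kampen's theorem. ∎

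## 6. Proof of Theorem B

**Proposition 6.** *For each $2\le n\le8$ there is a symplectic manifold $M$ with $b_1(M)>0$, containing a Lagrangian torus whose two surgeries $M_\pm$ along one curve are both simply connected. The manifolds $M_\pm$ are as in Lemma 3, with $i+j=n-1$.*

*Proof.* First let $2\le n\le7$. Write $n-1=i+j$ with $i\in\{1,2\}$ and $j\in\{0,2,4\}$.

Let $Z_\pm$ be obtained from $B_i$ by $+$-surgery on $T_1$ along $x$ and $\pm$-surgery on $T_2$ along $y$. By Lemma 2, the following relations hold in $\pi_1(Z_\pm\setminus F_i)$:
$$[y,a]=1,\qquad x^{-1}=[b^{-1},y^{-1}],\qquad y^{\mp1}=[x^{-1},b].\tag{3}$$
The group $\pi_1(Z_\pm)$ is therefore generated by $a,b,y$. By Lemma 4, $\pi_1(F_i)\to\pi_1(Z_\pm)$ is onto, and $\bar x,\bar y$ vanish in $H_1(Z_\pm)$.

In each case below we obtain a manifold $A$ from $B_j$ by $b_1(B_j)-2$ Luttinger surgeries away from $F_j$. We let $M_\pm$ be the sum of $A$ and $Z_\pm$, with the same gluing for both signs. We let $M$ be the manifold obtained by omitting the surgery on $T_2\subset B_i$.

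We first check that $b_1(M)>0$. Before any surgery, the first homology of the sum surjects onto the cokernel of $H_1(F)\to H_1(B_j)\oplus H_1(B_i)$. This cokernel has rank at least $b_1(B_j)$. Each torus surgery lowers $b_1$ by at most one, and $M$ involves $b_1(B_j)-1$ surgeries. Hence $b_1(M)\geq 1$.

**Case $j=4$.** Take $A=B_4$. Choose the gluing to send the homology classes $\bar x,\bar y$ to $e_1,f_1$. This is possible because both pairs have intersection number one and the mapping class group surjects onto $Sp(4,\mathbb Z)$. By Lemma 5 and (2), $\pi_1(M_\pm)$ is a quotient of $\mathbb Z^2$ in which both generators vanish.

**Case $j=2$.** Obtain $A$ from a separate copy of $B_2$ by $+$-surgeries on $T_1$ along $a$ and on $T_2$ along $y$. We mark the loops of this copy with primes. By Lemma 2, $\pi_1(A)$ is generated by $x',y',a',b'$, the element $a'$ is central, and
$$[x',y']=1,\qquad a'^{-1}=[b'^{-1},y'^{-1}],\qquad y'^{-1}=[x'^{-1},b'].$$
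Modulo $a'$, the element $y'$ is central. Modulo both, the group is abelian. So $\pi_1(A)$ is nilpotent, and $H_1(A)$ is generated by $x'$ and $b'$, with $y'=0$.

Choose the gluing to send the homology classes $\bar x,\bar y$ to $\bar x',\ \bar y'+\bar b'$. This pair also has intersection number one, and its image generates $H_1(A)$. By Lemma 5, $\pi_1(M_\pm)$ is nilpotent and perfect, hence trivial.

**Case $j=0$.** The cancellation in this case follows [AP2]. Take $B_0=Q\times F_i$, and call the coordinate loops of its first factor $u,v$.

Let $P_1,P_2\subset F_i$ be disjoint regular neighbourhoods of $\bar a\cup\bar b$ and $\bar x\cup\bar y$. At each end, $\tau$ leaves the base point in the quadrant between the two outgoing loops. We can therefore identify each $P_k$ with $P$ so that its two loops become the coordinate loops and $\tau\cap P_k$ becomes $L\cap P$.

Regard $P\times P_1$, with its factors interchanged, and $P\times P_2$ as two copies of the model in Lemma 2. The model loops $(x,y,a,b)$ become
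$$(\bar a,\bar b,u,v)\qquad\text{and}\qquad(u,v,\bar x,\bar y),$$
respectively. The four resulting tori are products of curves. They are Lagrangian, and their product framings are Lagrangian framings. In each copy do $+$-surgery on $T_1$ along the model loop $x$ and on $T_2$ along the model loop $y$. Call the result $A$.

The four tori miss both $Q\times\tau$ and $(D\cup L)\times F_i$. The first fact identifies the loops $u,v$ of the two copies along $\tau$. The second lets us slide $\{o\}\times F_i$ along $L$ to the boundary $\partial D\times F_i$. Lemma 2 now gives the following relations in $\pi_1(A\setminus F_0)$:
$$[\bar a,u]=1,\qquad \bar a^{-1}=[v^{-1},\bar b^{-1}],\qquad \bar b^{-1}=[\bar a^{-1},v],\tag{4}$$
$$u^{-1}=[\bar y^{-1},v^{-1}],\qquad v^{-1}=[u^{-1},\bar y].\tag{5}$$

Glue $A$ to $Z_\pm$ by the identity of $F_i$, matching the product framing with the framing of Lemma 4. In $\pi_1(M_\pm)$ we then have $\bar a=a$, $\bar b=b$ and $\bar y=y$.

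By (3) and (4), $a$ commutes with $y$ and $u$. By (5) it commutes with $v$. So (4) gives $b=1$ and then $a=1$. Next (3) gives $y=1$ and $x=1$, for either sign. Finally (5) gives $u=v=1$.

The meridian of $F_0$ is conjugate to $[u,v]^{\pm1}$, so it is trivial. Hence the map from $\pi_1(Z_\pm\setminus F_i)$ factors through $\pi_1(Z_\pm)$, which is generated by $a,b,y$. This map is therefore trivial, and in particular $\bar x=1$.

On the other side, the meridians of the four tori are commutators of loops already shown to be trivial. So the map from the fundamental group of their complement in $P\times F_i$ factors through $\pi_1(P\times F_i)$. All six generators of that group have trivial image. Torus fillings add no generators, so $\pi_1(M_\pm)=1$.

**The case $n=8$.** Let $M$ be the sum of $B_3$ and $B_4$, glued so as to match the bases in (2). The homomorphisms $g\mapsto0$, $h\mapsto1$ on the two sides agree on $H_1(F)$. Hence $b_1(M)>0$.

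The neck of the sum is $F\times[-1,1]\times S^1$ with a product form. Let $\gamma\subset F$ be a simple closed curve in the class $e_1+f_1$. Then $T=\gamma\times\{0\}\times S^1$ is Lagrangian. Its two surgeries along $\gamma$ are the products with $S^1$ of the $\pm1$ Dehn surgeries on $\gamma\subset F\times[-1,1]$, relative to the surface framing. They change the gluing by the two Dehn twists about $\gamma$, which act on homology by
$$\xi\mapsto\xi+k(\gamma\cdot\xi)\gamma,\qquad k=\pm1.$$

The classes $f_2-f_1$ and $e_2-2e_1$ vanish in $B_3$. After twisting, their images in $H_1(B_4)$ are
$$-k(g+h)\qquad\text{and}\qquad-g+2k(g+h).$$
For $k=\pm1$ these generate $\mathbb Z^2$. Lemma 5, with $A=B_4$ and $Z=B_3$, gives $\pi_1(M_\pm)=1$. ∎

### Completion of the proof

By Lemma 3, the manifolds $M_\pm$ are minimal, with $e=n+3$ and $\sigma=1-n$. They are simply connected, so $b^+=1$, $b^-=n$ and $K^2=9-n$. Their intersection forms are odd, since $8\nmid\sigma$. By Freedman's theorem [Fr], both are homeomorphic to $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$.

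By (F4), both have $K\cdot[\omega]>0$, so neither has type $0$. By Theorem C, one has type $+$ and the other has type $-$. Name them $X_n^+$ and $X_n^-$ according to their type.

*Proof of (1).* The signature is non-zero, so any diffeomorphism would preserve orientation. Theorem A excludes this.

*Proof of (2).* Theorem A excludes complex structures inducing the symplectic orientation. Suppose $X_n^-\#r\overline{\mathbb{CP}}{}^2$ had a complex structure inducing the opposite orientation, and put $m=n+r\ge2$. This simply connected surface would have
$$b^+=m,\qquad c_2=m+3,\qquad c_1^2=5m+3>9.$$
By the Enriques–Kodaira classification it would be of general type, so $m$ would be odd. The Bogomolov–Miyaoka–Yau inequality $c_1^2\le3c_2$ gives $m\le3$. So $m=3$ and equality holds. The surface would then be a compact ball quotient [BHPV], which cannot be simply connected.

*Proof of (3).* Consider the symplectic manifolds $X_m^\pm\#(n-m)\overline{\mathbb{CP}}{}^2$ for $2\le m\le n$. By Theorem A and the blow-up formula, the basic classes of $SW^\circ$ are the $2^{n-m+1}$ classes $\pm K\pm E_1\pm\dots\pm E_{n-m}$. So the number of basic classes determines $m$, and $\|SW\|$ determines the sign. The rational surface has no basic classes. This gives $2(n-1)+1$ distinct smooth manifolds.

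*The case $K^2=8$.* In [FPS, §4], eight Luttinger surgeries are performed on the product of two genus two surfaces. Each identifies one of the eight standard generators with a null-homologous meridian. So the result has $H_1=0$ for either sign of the last surgery, while $b_1>0$ before that surgery.

Both results have $e=4$ and $\sigma=0$, hence $b^+=1$ and $K^2=8$. By (F7), both are minimal of Kodaira dimension two. By Theorem C they have opposite types. We make no claim that these two manifolds are simply connected. ∎

## References

[A] A. Akhmedov, Small exotic 4-manifolds, *Algebr. Geom. Topol.* 8 (2008).

[ADK] D. Auroux, S. Donaldson, L. Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, *Math. Ann.* 326 (2003).

[AP1] A. Akhmedov, B. D. Park, Exotic smooth structures on small 4-manifolds, *Invent. Math.* 173 (2008).

[AP2] A. Akhmedov, B. D. Park, Exotic smooth structures on small 4-manifolds with odd signatures, *Invent. Math.* 181 (2010).

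[Ba] R. Barlow, A simply connected surface of general type with $p_g=0$, *Invent. Math.* 79 (1985).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BK1] S. Baldridge, P. Kirk, A symplectic manifold homeomorphic but not diffeomorphic to $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$, *Geom. Topol.* 12 (2008).

[BK2] S. Baldridge, P. Kirk, Constructions of small symplectic 4-manifolds using Luttinger surgery, *J. Differential Geom.* 82 (2009).

[BK3] S. Baldridge, P. Kirk, A symplectic genus 2 surface in an exotic $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$ with simply connected complement, arXiv:2612.00541.

[CLO] F. Connolly, H. V. Lê, K. Ono, Almost complex structures which are compatible with Kähler or symplectic structures, *Ann. Global Anal. Geom.* 15 (1997).

[FM] R. Friedman, J. Morgan, Algebraic surfaces and Seiberg–Witten invariants, *J. Algebraic Geom.* 6 (1997).

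[FPS] R. Fintushel, B. D. Park, R. Stern, Reverse engineering small 4-manifolds, *Algebr. Geom. Topol.* 7 (2007).

[Fr] M. Freedman, The topology of four-dimensional manifolds, *J. Differential Geom.* 17 (1982).

[FS1] R. Fintushel, R. Stern, Immersed spheres in 4-manifolds and the immersed Thom conjecture, *Turkish J. Math.* 19 (1995).

[FS2] R. Fintushel, R. Stern, Knots, links, and 4-manifolds, *Invent. Math.* 134 (1998).

[G] R. Gompf, A new construction of symplectic manifolds, *Ann. of Math.* 142 (1995).

[HL] C.-I. Ho, T.-J. Li, Luttinger surgery and Kodaira dimension, *Asian J. Math.* 16 (2012).

[Ki] P. Kirk, On the fundamental group calculation associated to reverse-engineering an exotic $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ and $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, arXiv:2608.21997.

[LL1] T.-J. Li, A.-K. Liu, General wall crossing formula, *Math. Res. Lett.* 2 (1995).

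[LL2] T.-J. Li, A.-K. Liu, The equivalence between SW and Gr in the case where $b^+=1$, *Int. Math. Res. Not.* (1999).

[LL3] T.-J. Li, A.-K. Liu, Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$, *J. Differential Geom.* 58 (2001).

[LP] Y. Lee, J. Park, A simply connected surface of general type with $p_g=0$ and $K^2=2$, *Invent. Math.* 170 (2007).

[MMS] J. Morgan, T. Mrowka, Z. Szabó, Product formulas along $T^3$ for Seiberg–Witten invariants, *Math. Res. Lett.* 4 (1997).

[MS] D. McDuff, D. Salamon, A survey of symplectic 4-manifolds with $b^+=1$, *Turkish J. Math.* 20 (1996).

[P1] J. Park, Non-complex symplectic 4-manifolds with $b_2^+=1$, arXiv:math/0108220.

[P2] J. Park, Simply connected symplectic 4-manifolds with $b_2^+=1$ and $c_1^2=2$, *Invent. Math.* 159 (2005).

[PPS] H. Park, J. Park, D. Shin, A simply connected surface of general type with $p_g=0$ and $K^2=3$, and the companion paper for $K^2=4$, *Geom. Topol.* 13 (2009).

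[SS] A. Stipsicz, Z. Szabó, An exotic smooth structure on $\mathbb{CP}^2\#6\overline{\mathbb{CP}}{}^2$, *Geom. Topol.* 9 (2005).

[St] R. Stern, Will we ever classify simply-connected smooth 4-manifolds?, arXiv:math/0502164.

[T1] C. Taubes, The Seiberg–Witten invariants and symplectic forms, *Math. Res. Lett.* 1 (1994).

[T2] C. Taubes, More constraints on symplectic forms from Seiberg–Witten invariants, *Math. Res. Lett.* 2 (1995).

[T3] C. Taubes, SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves, *J. Amer. Math. Soc.* 9 (1996).

[U] M. Usher, Minimality and symplectic sums, *Int. Math. Res. Not.* (2006), Art. ID 49857.
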